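\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \textit{#2}\par\nopagebreak}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
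\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\DB}{\underline{\Omega}^0}

\begin{document}
\title[Good minimal models for rigid analytic spaces]{Good minimal models and abundance\\ for rigid analytic spaces with projective reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid analytic space with projective reduction over a non-Archimedean field of residue characteristic zero. We prove that, after a finite field extension, $X$ has a good minimal model or is bimeromorphic to a Fano fibration. The space $X$ need not be algebraic, its dimension is arbitrary, and log canonical boundaries are allowed. We deduce abundance, finite generation of log canonical rings, and the equivalence of uniruledness with Kodaira dimension $-\infty$ for such spaces.

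The proof takes as input the existence of good minimal models for algebraic varieties, which is classical up to dimension three and is the subject of 2026 preprints in general. We first run a minimal model program on a formal model, scaling by a line bundle that exists only on the special fiber. We then lift pluricanonical sections from the special fiber by means of a new injectivity theorem, in which the complement of the boundary may be replaced by any of its nilpotent thickenings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $K$ be a complete non-trivially valued non-Archimedean field whose residue field has characteristic zero. Higher-dimensional birational geometry of rigid analytic spaces over $K$ has so far been developed for locally projective morphisms. In that setting, Murayama proved Kawamata--Viehweg vanishing \cite{Mur25}, and Lyu and Murayama constructed the klt minimal model program with scaling \cite{LM}. With a view to the log canonical case, Murayama then proved injectivity and torsion-freeness theorems of Ambro--Fujino type \cite{Mur24}.

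All of these proofs use that a projective morphism to an affinoid is algebraic. When the base is a point, they concern only projective varieties. They therefore leave open the two basic classification questions for a smooth proper rigid space $X$.
\begin{enumerate}[label=$(\arabic*)$]
\item Is $X$ bimeromorphic to a minimal model or to a Fano fibration?
\item Is the canonical divisor of a minimal model semiample?
\end{enumerate}
For non-algebraic spaces, we know of such a theory only in dimension two \cite{Uen87,Mit11}.

Some hypothesis is necessary. The Hopf surface $(\bA^2-\{0\})/q^\ZZ$, where $0<|q|<1$, has Kodaira dimension $-\infty$ and contains no rational curve. Over $\CC$, such examples are excluded by the K\"ahler condition. The minimal model theory of K\"ahler spaces is developed in \cite{HP16,CHP16} for threefolds and in the preprints \cite{HX26,Ope26b,HuL26} in higher dimension. The following non-Archimedean substitute for the K\"ahler condition was studied by Li \cite{Li20} and by Hansen and Li \cite{HL20}.

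\begin{definition}
A proper rigid space over $K$ has \textsl{projective reduction} if it is the generic fiber of a flat proper formal $\cO_K$-scheme whose special fiber is projective over the residue field.
\end{definition}

No ample line bundle on the special fiber is required to lift. Thus the generic fiber of any formal deformation of a projective scheme has projective reduction. This includes many non-algebraic tori, K3 surfaces, and hyperk\"ahler spaces.

\subsection{Overview of this paper}
We answer both questions for spaces with projective reduction. We prove:
\begin{enumerate}[label=$(\arabic*)$]
\item The existence of good minimal models or Fano fibrations (Theorem \ref{thm:A}), with abundance, finite generation, and a uniruledness criterion as consequences (Corollary \ref{cor:B}).
\item A relative version for proper formal schemes with projective special fiber (Theorem \ref{thm:C}).
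\item An injectivity theorem for nilpotent thickenings (Theorem \ref{thm:D}).
\item An extension theorem for pluricanonical sections, with no projectivity hypothesis (Theorem \ref{thm:E}).
\end{enumerate}
We use the following statement about algebraic varieties as a black box.

\begin{theorem}[Good minimal models for varieties {\cite[Theorem 11.1]{Ope26a}, \cite[Theorem 1.1]{HJL26}}]\label{thm:GM}
Let $(W,B)$ be a complex log canonical pair with rational boundary, projective over a quasi-projective variety $T$. If $K_W+B$ is pseudoeffective over $T$, then $(W,B)$ has a good minimal model over $T$. If $K_W+B$ is nef over $T$, then it is semiample over $T$.
\end{theorem}

Both references are preprints from 2026, and the relative formulation is that of \cite{HJL26}. Theorem \ref{thm:GM} enters only in Lemma \ref{lem:finite} and in \S\ref{ss:proofC}. Theorems \ref{thm:D} and \ref{thm:E} do not depend on it. If $K$ is discretely valued, then Theorem \ref{thm:A} and Corollary \ref{cor:B} use it only for $\dim W\le\dim X$, so for threefolds over such fields the classical results \cite{KMM94,Sho96} suffice. Our methods do not apply to $p$-adic fields.

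\subsection{Good minimal models and abundance}
The next definition records the usual relation between a pair and the output of a minimal model program.

\begin{definition}\label{def:negative}
Let $(X,\Delta)$ and $(X',\Delta')$ be log canonical pairs on normal proper rigid spaces. We call $(X',\Delta')$ a \textsl{negative model} of $(X,\Delta)$ if there are projective bimeromorphic morphisms $p\colon W\to X$ and $q\colon W\to X'$, with $W$ smooth, such that:
\begin{enumerate}[label=$(\alph*)$]
\item Every $p$-exceptional divisor is $q$-exceptional, and $\Delta'=q_*p_*^{-1}\Delta$.
\item We have $p^*(K_X+\Delta)=q^*(K_{X'}+\Delta')+F$, where $F$ is effective and $q$-exceptional, and $\Supp F$ contains every $q$-exceptional prime divisor that is not $p$-exceptional.
\end{enumerate}
\end{definition}

\begin{mainthm}[Good minimal models and Fano fibrations exist]\label{thm:A}
Let $X$ be a smooth, proper, geometrically connected rigid space over $K$ with projective reduction. Let $\Delta$ be a $\QQ$-divisor on $X$ with simple normal crossing support and coefficients in $[0,1]$. After a finite extension of $K$, the pair $(X,\Delta)$ has a negative model $(X',\Delta')$ with projective reduction for which one of the following holds.
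\begin{enumerate}[label=$(\roman*)$]
\item $K_{X'}+\Delta'$ is semiample.
\item There is a projective surjective morphism $\varphi\colon X'\to Z$ with connected fibers onto a normal proper rigid space, such that $\dim Z<\dim X'$ and $-(K_{X'}+\Delta')$ is $\varphi$-ample.
\end{enumerate}
\end{mainthm}

We make no claim of $\QQ$-factoriality, or about the relative Picard number in $(ii)$.

\begin{maincor}\label{cor:B}
Let $(X,\Delta)$ be a log canonical pair with rational boundary, where $X$ is a normal connected proper rigid space over $K$ with projective reduction.
\begin{enumerate}[label=$(\roman*)$]
\item \textup{(Abundance)} If $(K_X+\Delta)\cdot C\ge0$ for every closed curve $C\subseteq X$, then $K_X+\Delta$ is semiample.
\item \textup{(Finite generation)} The $K$-algebra $\bigoplus_{m\ge0}H^0(X,\cO_X(\lfloor m(K_X+\Delta)\rfloor))$ is finitely generated.
\item \textup{(Uniruledness)} Suppose $X$ is smooth. Then $H^0(X,\omega_X^m)=0$ for all $m>0$ if and only if, over a finite extension of $K$, there is a nonconstant morphism $g\colon\bP^1\to X$ with $g^*T_X$ globally generated.
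\end{enumerate}
\end{maincor}

\subsection{The minimal model program for formal schemes}
Let $k$ be a field of characteristic zero. We deduce Theorem \ref{thm:A} from a relative statement over $k[[t]]$. It concerns \textsl{tame pairs} (Definition \ref{def:tame}), a class that contains the strictly semistable formal schemes and is preserved by flips.

\begin{mainthm}[The formal minimal model program]\label{thm:C}
Let $A$ be a $k[[t]]$-algebra topologically of finite type. Let $(\fX,\Delta)$ be a tame pair that is proper over $\Spf A$ and whose special fiber is projective over $A/tA$. There is a finite sequence
\[
(\fX,\Delta)=(\fX^0,\Delta^0)\dashrightarrow(\fX^1,\Delta^1)\dashrightarrow\cdots\dashrightarrow(\fX^l,\Delta^l)
\]
of steps of the minimal model program over $\Spf A$, in the sense of Definition \ref{def:step}, through tame pairs with projective special fibers, such that one of the following holds.
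\begin{enumerate}[label=$(\roman*)$]
\item $K_{\fX^l}+\Delta^l$ is semiample.
\item There is a projective morphism $\varphi\colon\fX^l\to\fZ$ to a normal formal scheme of smaller dimension, proper over $\Spf A$, such that $\varphi_*\cO_{\fX^l}=\cO_\fZ$ and $-(K_{\fX^l}+\Delta^l)$ is $\varphi$-ample.
\end{enumerate}
\end{mainthm}

The idea of extending steps of the program from a projective fiber to a non-projective family is due to Koll\'ar and Mori \cite[\S12]{KM92}. Koll\'ar \cite{Kol21a} carried it out in every dimension for fibers with canonical singularities. Our special fibers are reducible, and a flip can create new divisors on their components, so the program on $\fX$ does not restrict to a program on the fiber. We contract whole extremal faces, as in \cite{Kol21b}, and we prove termination by adapting Shokurov's special termination in the form given by Fujino \cite{Fuj07}. For projective families over $k[[t]]$, see \cite{KNX18}.

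\subsection{Injectivity and extension theorems}
At the end of the program, semiampleness must be carried from the special fiber to $\fX$. The torsion-freeness theorem of \cite{Mur24} would do this if $\fX\to\Spf A$ were projective. We use the following theorem in its place. Simple normal crossing pairs, which may be reducible, are recalled in \S\ref{ss:injconv}.

\begin{mainthm}[The injectivity theorem for nilpotent thickenings]\label{thm:D}
Let $(S,\Theta)$ be a simple normal crossing pair, proper over $T=\bA^d_k$. Let $\sN$ be an invertible sheaf on $S$ with an isomorphism $\sN^m\simeq\cO_S(m\Theta)$, where $m\ge2$ and $m\Theta$ is integral. Set $V=S-\Supp\Theta$, so that $\sN^m|_V$ is trivialized. Let $V\subseteq V'$ be a nilpotent thickening of schemes of finite type over $T$. Let $\sN'$ be an invertible sheaf on $V'$, with a trivialization of $\sN'^m$, extending $\sN|_V$ and its trivialization. Then the composition of restriction and trace
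\[
H^i(S,\omega_S^\bullet\otimes\sN)\longrightarrow H^i(V,\omega_V^\bullet\otimes\sN)\longrightarrow H^i(V',\omega_{V'}^\bullet\otimes\sN')
\]
is injective for every $i$.
\end{mainthm}

For $V'=V$, this is the injectivity theorem of Esnault--Viehweg, Ambro, and Fujino \cite{EV92,Amb14,Fuj17}. For $\Theta=0$, it is of the type proved by Du Bois--Jarraud \cite{DJ74}, Kov\'acs--Schwede \cite{KS16}, and Ma--Schwede--Shimomoto \cite{MSS17}, whose method we build on. What matters for us is that $\sN'$ need only be given away from $\Theta$.

\begin{mainthm}[Pluricanonical sections extend]\label{thm:E}
Let $A$ be as in Theorem \ref{thm:C}. Let $(\fX,\Delta)$ be a locally stable pair \textup{(}Definition \ref{def:stable}\textup{)} that is proper over $\Spf A$, with special fiber $X_0$. Let $m\ge2$ be such that $m\Delta$ is integral and $\sL=\cO_\fX(m(K_\fX+\Delta+X_0))$ is invertible. If $\sL|_{X_0}$ is globally generated, then
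\[
H^0(\fX,\sL)\longrightarrow H^0(X_0,\sL|_{X_0})
\]
is surjective. In particular, $\sL$ is globally generated.
\end{mainthm}

The model for Theorem \ref{thm:E} is Levine's theorem on smooth families \cite{Lev83}; see also \cite[12.5.5]{KM92}. Related infinitesimal liftings along a boundary divisor occur in \cite{Miy88,Ope26a}. Like Levine, we take a root of the section to be lifted. Unlike him, we do not differentiate in the base direction, which allows the family to degenerate.

\subsection{Notation}
We follow \cite{KM98,Kol13} for singularities of pairs, and we use the abbreviations lc, slc, and snc. Boundaries have rational coefficients, and $a(E;W,B)$ denotes the \emph{log} discrepancy. The whole space is not counted as an lc center. For a proper scheme over an affine base, the words nef, big, and ample are meant relative to that base. Theorems on complex varieties are applied over $k$ by the Lefschetz principle: the properties for which we invoke them are insensitive to extension of the ground field.

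\section{Preliminaries on formal schemes}
In this section, we define the pairs on which the program will run.

\subsection{Conventions}\label{ss:conv}
Set $R=k[[t]]$. Formal $R$-schemes are separated, flat, and topologically of finite type over $R$. For such an $\fX$, we write $X_n$ for the $k$-scheme defined by $t^{n+1}$.

If $\Spf C\subseteq\fX$ is open, we call $\Spec C$ a \textsl{chart}. The ring $C$ is excellent \cite{Val76} and has a dualizing complex, and $t$ lies in its Jacobson radical. Inclusions of affine opens induce regular morphisms of charts. A divisor on $\fX$ is a compatible system of divisors on charts. Normality, discrepancies, and lc centers are understood on charts. A component of a divisor is \textsl{vertical} if $t$ vanishes on it, and \textsl{horizontal} otherwise. Log resolutions of formal $R$-schemes exist and are compositions of blowups \cite[Theorems 1.1.6, 1.1.11, and 1.1.13]{Tem18}.

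The canonical sheaf $\omega_\fX$ is defined by the dualizing complex induced from $R$; see \cite[\S23]{LM}. Up to a shift, the exceptional pullback of this complex to $X_n$ is the dualizing complex of $X_n$ over $k$. In particular, if $\fX$ is regular and $S\le P$ are effective vertical divisors, then
\begin{equation}\label{eq:trace}
\omega_S=\omega_\fX(S)/\omega_\fX\subseteq\omega_\fX(P)/\omega_\fX=\omega_P,
\end{equation}
and this inclusion is the trace map.

A proper morphism of formal $R$-schemes is \textsl{projective} if some invertible sheaf on the source is relatively ample on the special fiber. In that case, over an open $\Spf C$ of the target, the source is the completion of a projective $C$-scheme $V$, its \textsl{algebraization}. Coherent sheaves, their cohomology, and canonical sheaves correspond under completion \cite[\S5]{EGAIII}, \cite[\S23]{LM}. The scheme $V$ is covered by regular morphisms from charts, so singularities and lc centers can be read off on either side.

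\subsection{Locally stable pairs and their strata}
\begin{definition}[Locally stable pairs]\label{def:stable}
A \textsl{locally stable pair} $(\fX,\Delta)$ consists of a connected normal formal $R$-scheme and an effective $\QQ$-divisor such that $K_\fX+\Delta$ is $\QQ$-Cartier and $(\fX,B)$ is lc, where $B\coloneqq\Delta+\dv(t)$. We set
\[
L\coloneqq(K_\fX+B)|_{X_0}\in\Pic(X_0)\otimes\QQ.
\]
\end{definition}
Note that $X_0$ is then reduced and has no component in common with $\Delta$.

\begin{definition}[Strata]
The \textsl{strata} of a locally stable pair are defined recursively. The normalization $W$ of a component of $X_0$, equipped with the different $B_W$ induced by $(\fX,B)$, is a stratum. If $(W,B_W)$ is a stratum, then so is the normalization of each component of $\lfloor B_W\rfloor$, equipped with its different. Strata reached by different chains are regarded as distinct.
\end{definition}

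There are finitely many strata. By adjunction \cite[\S4.1]{Kol13}, each is an lc pair on a variety finite over $X_0$, and $K_W+B_W$ is the pullback of $L$. Each nonzero coefficient of a different has the form $(r-1+\sum n_jb_j)/r$, where $r\ge1$ and $n_j\ge0$ are integers and the $b_j$ are coefficients of the given boundary. This operation preserves the descending chain condition (DCC). Hence:
\begin{equation}\label{eq:dcc}
\parbox{0.82\textwidth}{The coefficients of all $B_W$ lie in a DCC set $\Lambda\ni0$ that depends only on $\dim X_0$ and on a finite set containing the coefficients of $\Delta$.}
\end{equation}

\begin{definition}[Tame pairs]\label{def:tame}
A locally stable pair is \textsl{tame} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item Every lc center of $(\fX,B)$ lies in $\lfloor B\rfloor$, and $\lfloor B\rfloor$ is Cartier at its generic point.
\item For every stratum $(W,B_W)$, the pair is klt outside $\lfloor B_W\rfloor$.
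\end{enumerate}
\end{definition}

\subsection{Existence and first properties of tame pairs}
\begin{lemma}[Tame models exist]\label{lem:tame}
Let $\fX$ be a reduced formal $R$-scheme, let $\fD_1,\dots,\fD_r$ be closed formal subschemes, and let $b_j\in\QQ\cap[0,1]$. Let $U$ be a smooth dense Zariski open subset of the generic fiber on which the $\fD_j$ restrict to smooth divisors $D_j$ with snc sum. Then there are an integer $e\ge1$, a finite disjoint union $(\fX'',\Delta'')$ of tame pairs over $k[[t^{1/e}]]$, and a projective morphism $\fX''\to\fX$, such that over $U$ the pair $(\fX'',\Delta'')$ is the base change of $(U,\sum b_jD_j)$ to $k((t^{1/e}))$.
\end{lemma}
\begin{proof}
Blow up the $\fD_j$ and apply \cite[Theorems 1.1.6 and 1.1.13]{Tem18}. This gives a regular $\fX'$, projective over $\fX$ and unchanged over $U$, on which $B'=\Delta'+\dv(t)_{\mathrm{red}}$ has snc support. Here $\Delta'$ is the closure of $\sum b_jD_j$. Let $e$ be divisible by all multiplicities of $\dv(t)$, and let $\rho\colon\fX''\to\fX'$ be the normalized base change. The divisor $\dv(t^{1/e})$ is reduced by Abhyankar's lemma. Set $\Delta''=\rho^*\Delta'$ and $B''=\Delta''+\dv(t^{1/e})$.

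The Hurwitz formula gives $K_{\fX''}+B''=\rho^*(K_{\fX'}+B')$. Thus $(\fX'',B'')$ is lc, and its lc centers lie over those of $(\fX',B')$. The divisor $\lfloor B''\rfloor=\rho^*\lfloor\Delta'\rfloor+\dv(t^{1/e})$ is Cartier with support $\rho^{-1}(\lfloor B'\rfloor)$. This proves (T1).

By adjunction and induction, each stratum $(W,B_W)$ is finite and crepant over an snc pair $(W',B_{W'})$ obtained from $(\fX',B')$ by iterated restriction. By the Hurwitz formula again, $\lfloor B_W\rfloor$ is the preimage of $\lfloor B_{W'}\rfloor$, and $(W,B_W)$ is klt outside it. This proves (T2).
\end{proof}

\begin{lemma}[Perturbation to a klt pair]\label{lem:perturb}
Let $V$ be a chart or an algebraization. Let $(V,B)$ be an lc pair satisfying \textup{(T1)}, and let $M$ be an ample Cartier divisor on $V$. For every small rational $\varepsilon>0$, there is a klt pair $(V,B_\varepsilon)$ with $K_V+B_\varepsilon\sim_\QQ K_V+B+\varepsilon M$.
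\end{lemma}
\begin{proof}
Choose $a>0$ such that $\cO_V(\lfloor B\rfloor+aM)$ is globally generated. This sheaf is invertible at the generic points of the finitely many lc centers. Since $k$ is infinite, one section generates it at all of them. Let $G$ be the divisor of this section, and set $B_\varepsilon=B+(\varepsilon/a)(G-\lfloor B\rfloor)$.

Fix a log resolution of $(V,B+G)$. By (T1), every divisor on it with log discrepancy $0$ for $(V,B)$ has negative coefficient in the pullback of the Cartier divisor $G-\lfloor B\rfloor$. Hence $(V,B_\varepsilon)$ is klt for small $\varepsilon$.
\end{proof}

\begin{lemma}[The special fiber is slc]\label{lem:slc}
If $(\fX,\Delta)$ is tame, then $(X_0,\Delta|_{X_0})$ is slc and $K_{X_0}+\Delta|_{X_0}=L$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:perturb} with $M=0$, every chart $V$ carries a klt pair $(V,\Gamma)$. Let $\pi\colon V'\to V$ be a log resolution, and write $K_{V'}+\Gamma'=\pi^*(K_V+\Gamma)$. Kawamata--Viehweg vanishing for $\QQ$-schemes \cite{Mur25} gives $\RR\pi_*\cO_{V'}(-\lfloor\Gamma'\rfloor)=\cO_V$, so $\cO_V\to\RR\pi_*\cO_{V'}$ splits. Dually, $\omega_V^\bullet$ is a summand of a shift of $\RR\pi_*\omega_{V'}$, which is a sheaf by the same vanishing theorem. Thus $V$, and hence $X_0$, is Cohen--Macaulay.

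By the classification of lc surface pairs \cite[Theorem 2.31]{Kol13}, at each point of codimension one $X_0$ is either regular or has a node that is not on $\Supp\Delta$. The formula for $L$ therefore holds in codimension one, and so everywhere. The normalization of $X_0$ with its different is a disjoint union of strata, and hence is lc.
\end{proof}

\part{Injectivity and extension theorems}
In this part, we prove Theorems \ref{thm:D} and \ref{thm:E}. The minimal model program is not used.

\section{An injectivity theorem for nilpotent thickenings}
We first prove a statement for Du Bois pairs and then pass to a cyclic cover.

\subsection{Conventions}\label{ss:injconv}
In this section, schemes are separated and of finite type over $k$, the symbol $\omega^\bullet$ denotes the dualizing complex relative to $k$, and $T=\bA^d_k$. Our data descend to a finitely generated field, and our assertions are invariant under field extension. We therefore take $k=\CC$ in the proofs.

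A \textsl{simple normal crossing pair} $(S,\Theta)$ is a scheme with a $\QQ$-divisor that is locally \'etale over a pair of the form
\begin{equation}\label{eq:model}
\Bigl(\{z_1\cdots z_c=0\}\times\bA^r,\ \sum\nolimits_i\theta_i\{x_i=0\}\Bigr),\qquad \theta_i\in\QQ\cap[0,1].
\end{equation}
Here $z_1,\dots,z_c$ and $x_1,\dots,x_r$ are the coordinates on $\bA^c$ and $\bA^r$.

\subsection{The Deligne--Du Bois complex of a pair}
Let $Z$ be reduced, and let $\Gamma\subseteq Z$ be a reduced closed subscheme with ideal $\cI_\Gamma$. The bounded coherent complex $\DB_{Z,\Gamma}$ sits in an exact triangle $\DB_{Z,\Gamma}\to\DB_Z\to\DB_\Gamma\to$ and receives a natural map from $\cI_\Gamma$. We use four standard properties; see \cite[\S\S3--4]{Kov11} and \cite[Chapter 6]{Kol13}.
\begin{enumerate}[label=(DB\arabic*)]
\item If $Z$ and $\Gamma$ are Du Bois, then $\cI_\Gamma\simeq\DB_{Z,\Gamma}$.
\item If $g\colon Z\to Y$ is proper, $\Gamma=g^{-1}(\Sigma)$, and $g$ is an isomorphism over $Y-\Sigma$, then $\DB_{Y,\Sigma}\simeq\RR g_*\DB_{Z,\Gamma}$.
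\item If $H$ is a general member of a basepoint-free linear system, then $\DB_{Z,\Gamma}\otimes\cO_Z(-H)\simeq\DB_{Z,\Gamma\cup H}$, by an isomorphism that is the identity off $H$.
\item If $Z$ is proper, then $H^i_c(Z-\Gamma,\CC)\to H^i(Z,\DB_{Z,\Gamma})$ is surjective for all $i$.
\end{enumerate}
Property (DB2) is descent for acyclic squares. Property (DB3) follows from Bertini's theorem and the projection formula on a cubical hyperresolution of the pair. Property (DB4) comes from the degeneration of the Hodge spectral sequence.

\subsection{The injectivity theorem for Du Bois pairs}
\begin{proposition}\label{prop:dubois}
Let $Y$ be proper over $T$, and let $\Sigma\subseteq Y$ be a closed subscheme with dense complement $V$. Suppose $Y$ and $\Sigma$ are Du Bois. Let $V\subseteq V'$ be a nilpotent thickening over $T$. Then
\begin{equation}\label{eq:dubois}
\Ext^i_Y(\cI_\Sigma,\omega_Y^\bullet)\longrightarrow H^i(V,\omega_V^\bullet)\longrightarrow H^i(V',\omega^\bullet_{V'})
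\end{equation}
is injective for every $i$.
\end{proposition}
\begin{proof}
We compactify the thickening and then use Hodge theory on its reduction.

\step{1}{Compactifying $V'$.}
By Nagata's theorem, $V'$ is a dense open subscheme of a scheme $Z'$ with a proper morphism $h\colon Z'\to\bP^d$ extending $V'\to T$. Set $Z=Z'_{\mathrm{red}}$ and $\Gamma=Z-V$, and let a subscript $T$ denote restriction over $T$. After blowing up a closed subscheme disjoint from $V'$, we may assume that the identity of $V$ extends to a proper morphism $g\colon Z_T\to Y$ \cite[5.7.12]{RG71}. Since $V$ is dense in $Z_T$, we have $g^{-1}(V)=V$. By (DB1), (DB2), and duality,
\begin{equation}\label{eq:identify}
\Ext^i_Y(\cI_\Sigma,\omega_Y^\bullet)\simeq H^i\bigl(Z'_T,\DD(\DB_{Z,\Gamma})\bigr),\qquad\text{where }\DD=\RR\mathcal{H}om_{Z'}(-,\omega^\bullet_{Z'}).
\end{equation}
Let $\cJ\subseteq\cO_{Z'}$ be the ideal of $\Gamma$. For $a\ge1$, the map $\cJ^a\to\cI_\Gamma\to\DB_{Z,\Gamma}$ induces a map of coherent sheaves on $\bP^d$:
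\[
\vartheta_a\colon R^ih_*\DD(\DB_{Z,\Gamma})\longrightarrow R^ih_*\DD(\cJ^a).
\]

\step{2}{Each $\vartheta_a$ is injective.}
Fix $a$ and take $l\gg0$. The sheaf $(\ker\vartheta_a)(l)$ is globally generated, so it suffices to show that $\vartheta_a(l)$ is injective on global sections. By Serre vanishing and duality, the map on global sections is dual to
\begin{equation}\label{eq:surj}
H^{-i}\bigl(Z',\cJ^a\otimes h^*\cO(-l)\bigr)\longrightarrow H^{-i}\bigl(Z,\DB_{Z,\Gamma}\otimes h^*\cO(-l)\bigr).
\end{equation}
Let $\sigma$ be a general section of $\cO_{\bP^d}(l)$, and let $H\subseteq Z$ be the zero locus of $h^*\sigma$. By (DB3), the target of \eqref{eq:surj} is $H^{-i}(Z,\DB_{Z,\Gamma\cup H})$.

The analytifications of $Z$ and $Z'$ have the same underlying space. Let $j$ be the inclusion of $V-H$ in this space. On $V-H$, the sheaf $\cJ^a\otimes h^*\cO(-l)$ has the section $h^*\sigma^{-1}$. We obtain maps
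\[
j_!\CC\longrightarrow\bigl(\cJ^a\otimes h^*\cO(-l)\bigr)^{\mathrm{an}}\longrightarrow\bigl(\DB_{Z,\Gamma\cup H}\bigr)^{\mathrm{an}}.
\]
Their composition is the natural map, since by adjunction this can be checked on $V-H$. It is surjective on cohomology by (DB4). Thus \eqref{eq:surj} is surjective by GAGA.

\step{3}{Conclusion of proof.}
Since $T$ is affine, Step 2 shows that the group \eqref{eq:identify} injects into $\Ext^i_{Z'_T}(\cJ^a,\omega^\bullet_{Z'_T})$ for every $a$. It therefore injects into the direct limit over $a$. This limit is $H^i(V',\omega^\bullet_{V'})$ by Deligne's formula \cite[Appendix, Proposition 4]{Har66}. Over $V'$, the map $\cJ^a\to\DB_{Z,\Gamma}$ is the quotient $\cO_{V'}\to\cO_V$, so the resulting injection is \eqref{eq:dubois}.
\end{proof}

\subsection{The injectivity theorem for simple normal crossing pairs}
\begin{proof}[Proof of Theorem \ref{thm:D}]
Consider the cyclic cover
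\[
\rho\colon Y=\Spec_S\bigoplus_{j=0}^{m-1}\sN^{-j}(\lfloor j\Theta\rfloor)\longrightarrow S,
\]
and let $\Sigma$ be the reduced preimage of $\Supp\Theta$. \'Etale locally, in the notation of \eqref{eq:model}, we have $Y=\{z_1\cdots z_c=0\}\times Y_1$, where $Y_1$ is the normalization of $\{y^m=\prod x_i^{m\theta_i}\}$; see \cite[\S3]{EV92}. The scheme $Y_1$ is a disjoint union of normal toric varieties. Both $Y$ and $\Sigma$ are unions of orbit closures in $\bA^c\times Y_1$, hence unions of lc centers of a toric lc pair. They are Du Bois by \cite[Theorem 1.4]{KK10}.

The sheaf $\rho_*\cI_\Sigma$ is graded by $\ZZ/m\ZZ$, and its part of degree one is $\sN^{-1}$. Indeed, suppose $0<\theta_i\le1$. A monomial $x^\alpha y$ vanishes over $\{x_i=0\}$ exactly when $\alpha_i+\theta_i>0$, that is, when $\alpha_i\ge0$.

The scheme $\tilde V'=\Spec_{V'}\bigoplus_{j=0}^{m-1}\sN'^{-j}$ is a nilpotent thickening of $Y-\Sigma$ over $T$. By Proposition \ref{prop:dubois} and duality for finite morphisms,
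\[
\Ext^i_S(\rho_*\cI_\Sigma,\omega_S^\bullet)\longrightarrow\bigoplus_{j=0}^{m-1}H^i(V',\omega^\bullet_{V'}\otimes\sN'^{j})
\]
is injective. This map respects the gradings, and its component for $j=1$ is the map in the theorem.
\end{proof}

\section{Extending pluricanonical sections from the special fiber}
In this section, we prove Theorem \ref{thm:E} by lifting sections one order at a time.

\subsection{Conventions}
We keep the notation of Theorem \ref{thm:E} and set $B=\Delta+X_0$. Choose a surjection $R\langle y_1,\dots,y_d\rangle\to A$. The functions $y_i$ make every $X_n$ proper over $T=\bA_k^d$.

\subsection{Comparison with a log resolution}
Let $\pi\colon\fX'\to\fX$ be a log resolution, and write $K_{\fX'}+B'=\pi^*(K_\fX+B)$. We require $\Supp B'\cup\Supp\dv(t)$ to be snc. Define reduced divisors $S$ and $G$ on $\fX'$ as follows:
\begin{itemize}
\item $S$ is the sum of all vertical prime divisors whose coefficient in $B'$ is an integer, zero included.
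\item $G$ is the sum of the horizontal components of $B'$ with coefficient one.
\end{itemize}
Thus every vertical prime divisor is a component of exactly one of $S$ and $\{B'\}$. The divisor $E=S+G-\lfloor B'\rfloor$ is effective and $\pi$-exceptional. Let $1_E$ be the canonical section of $\cO_{\fX'}(E)$, and set
\[
\sF=(\pi^*\sL)(E),\qquad\sN=\sF\otimes\omega_{\fX'}(S)^{-1}.
\]
Then $\sF|_S=\omega_S\otimes\sN$. Since $\pi^*\sL=\omega_{\fX'}^m(mB')$, we have
\begin{equation}\label{eq:root}
\sN^m\simeq(\pi^*\sL)^{m-1}\bigl(m(G+\{B'\})\bigr)\quad\text{on }\fX'.
\end{equation}

\begin{lemma}\label{lem:leray}
The map $H^1(X_0,\sL|_{X_0})\to H^1(S,\omega_S\otimes\sN)$ given by $o\mapsto1_E\cdot\pi^*o$ is injective.
\end{lemma}
\begin{proof}
By the Leray spectral sequence and the projection formula, it suffices to show that $\cO_{X_0}\to\pi_*\cO_S(E)$ is an isomorphism. We work on the algebraization of $\pi$ over a chart on which $\sL$ is trivial, and we push forward
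\[
0\longrightarrow\cO(E-S)\longrightarrow\cO(E)\longrightarrow\cO_S(E)\longrightarrow0.
\]
We have $\pi_*\cO(E)=\cO$. We also have $\pi_*\cO(E-S)=t\cO$, because $X_0$ is reduced, $S$ contains its strict transform, and $S\le\dv(t)$.

Next, $m(E-S)\sim m(K_{\fX'}+G+\{B'\})$. The torsion-freeness theorem \cite[Theorem A$(iii)$]{Mur24} applies to the projective morphism $\pi$ and the snc boundary $G+\{B'\}$. It says that each associated point of $R^1\pi_*\cO(E-S)$ is the image of a generic point of the source or of an lc center. These centers are components of intersections of components of $G$, and by the snc condition $t$ vanishes on none of them. Hence $R^1\pi_*\cO(E-S)$ has no $t$-torsion. Since $t$ kills $\pi_*\cO_S(E)$, the connecting map is zero.
\end{proof}

\subsection{Vanishing of the obstructions}
\begin{proof}[Proof of Theorem \ref{thm:E}]
Every section of $\sL|_{X_0}$ lies in a finite-dimensional $k$-space of sections that generates $\sL|_{X_0}$. Such a space is spanned by its general elements, so it suffices to lift a general element $s_0$.

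Let $D$ be the divisor of $\pi^*s_0$ on $S$, and set
\[
\Theta=(G+\{B'\})|_S+\tfrac{m-1}{m}D,\qquad V=S-\Supp\Theta.
\]
By Bertini's theorem, $(S,\Theta)$ is a simple normal crossing pair. By \eqref{eq:root}, the section $s_0^{m-1}$ gives an isomorphism $\sN^m|_S\simeq\cO_S(m\Theta)$. We show that every lift $s\in H^0(X_n,\sL)$ of $s_0$ lifts to $X_{n+1}$. Passing to the limit then proves surjectivity, and global generation follows by Nakayama's lemma.

\step{1}{The obstruction and the thickening.}
Choose an affine open cover $\{U_\alpha\}$ of $X_{n+1}$ and lifts $s_\alpha\in H^0(U_\alpha,\sL)$ of $s$. Write $s_\alpha-s_\beta=t^{n+1}o_{\alpha\beta}$. The class $o=[o_{\alpha\beta}]\in H^1(X_0,\sL|_{X_0})$ is the obstruction to lifting $s$.

Consider the divisor $P=S+(n+1)\dv(t)$ on $\fX'$. Since $S\le\dv(t)$, the scheme $P$ maps to $X_{n+1}$, and the ideal $t^{n+1}\cO_P\simeq\cO_S$ has square zero. Let $V'\subseteq P$ be the complement of $\Supp(G+\{B'\})$ and of the zero locus of $\pi^*s_0$. Every component of $P$ that is not in $S$ has been removed. Hence $V'$ is a nilpotent thickening of $V$ over $T$. Let $V'_\alpha\subseteq V'$ be the preimage of $U_\alpha$. We omit $\pi^*$ from now on.

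\step{2}{Constructing $\sN'$.}
On $V'_\alpha\cap V'_\beta$ we have $s_\alpha=u_{\alpha\beta}s_\beta$, where $u_{\alpha\beta}=1+t^{n+1}o_{\alpha\beta}/s_0$. For every $c\in\QQ$, the units
\[
u_{\alpha\beta}^c\coloneqq1+c\,t^{n+1}o_{\alpha\beta}/s_0
\]
form a cocycle. There is thus an invertible sheaf $\sN'$ on $V'$ with isomorphisms $\iota_\alpha\colon\sN|_{V'_\alpha}\to\sN'|_{V'_\alpha}$ satisfying
\[
\iota_\alpha=u_{\alpha\beta}^{-(m-1)/m}\iota_\beta.
\]
By \eqref{eq:root}, the section $s_\alpha^{m-1}$ trivializes $\sN^m|_{V'_\alpha}$. The sections $\iota_\alpha^{\otimes m}(s_\alpha^{m-1})$ agree on overlaps, so they trivialize $\sN'^m$. On $V$ we have $u_{\alpha\beta}=1$, and we recover $\sN|_V$ with the trivialization $s_0^{m-1}$. Theorem \ref{thm:D} now shows that
\begin{equation}\label{eq:useD}
H^1(S,\omega_S\otimes\sN)\longrightarrow H^1(V',\omega_P\otimes\sN')
\end{equation}
is injective.

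\step{3}{The obstruction becomes a coboundary on $V'$.}
Division by $t^{n+1}$ identifies $\omega_{\fX'}(S)|_P$ with $\omega_P$. By \eqref{eq:trace}, the trace map then becomes multiplication by $t^{n+1}$ from $\omega_{\fX'}(S)|_S$ to $\omega_{\fX'}(S)|_P$. Since $1_Es_\alpha$ is a section of $\sF=\omega_{\fX'}(S)\otimes\sN$, we can define
\[
\sigma_\alpha=(\mathrm{id}\otimes\iota_\alpha)(1_Es_\alpha)\in H^0\bigl(V'_\alpha,\omega_{\fX'}(S)|_P\otimes\sN'\bigr).
\]
On overlaps, $\sigma_\alpha=u_{\alpha\beta}^{-(m-1)/m}u_{\alpha\beta}\,\sigma_\beta=u_{\alpha\beta}^{1/m}\sigma_\beta$. Therefore
\[
m(\sigma_\alpha-\sigma_\beta)=t^{n+1}\,1_E\,o_{\alpha\beta}.
\]
The right side represents the image of $1_E\cdot o$ under \eqref{eq:useD}, and the left side is a coboundary. Hence $1_E\cdot o=0$, and $o=0$ by Lemma \ref{lem:leray}.
\end{proof}

\part{The minimal model program}
In this part, we prove Theorem \ref{thm:C} and deduce the results on rigid spaces.

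\section{The minimal model program for formal schemes}
The special fiber determines each contraction. The contraction is then a projective morphism, so its flip can be constructed algebraically.

\subsection{Conventions}\label{ss:mmpconv}
In this section, $(\fX,\Delta)$ is a tame pair that is proper over $\Spf A$, and $X_0$ is projective over $A/tA$. We fix $H\in\Pic(X_0)\otimes\QQ$ such that $L+c_0H$ is ample for some rational $c_0>0$. We do not assume that $H$ lifts to $\fX$.

\subsection{Contractions}
\begin{proposition}[Contractions exist; cf.\ {\cite[11.4]{KM92}}]\label{prop:contract}
Suppose $L$ is not nef, and let $\lambda$ be the least $c\ge0$ for which $L+cH$ is nef. Then $\lambda$ is rational and $0<\lambda<c_0$. There is a projective morphism $\varphi\colon\fX\to\fZ$ to a normal formal $R$-scheme, proper over $\Spf A$, with the following properties.
\begin{enumerate}[label=$(\roman*)$]
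\item $\varphi_*\cO_\fX=\cO_\fZ$, and $-(K_\fX+B)$ is $\varphi$-ample.
\item The restriction $\varphi_0\colon X_0\to Z_0$ is not finite, and $L+\lambda H=\varphi_0^*M$ for an ample $M\in\Pic(Z_0)\otimes\QQ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Clearly $0<\lambda<c_0$. The class $L+\lambda H$ is nef and not ample. It is a positive multiple of $(L+c_0H)+rL$, where $r=(c_0-\lambda)/\lambda$. By Lemma \ref{lem:slc}, the rationality and basepoint-free theorems for slc pairs \cite[Theorems 1.18 and 1.15]{Fuj14} apply. They show that $r$ is rational and that $L+\lambda H$ is semiample. Let $\varphi_0\colon X_0\to Z_0$ be the associated contraction, with $\varphi_{0*}\cO_{X_0}=\cO_{Z_0}$. Then $(ii)$ holds and $-L$ is $\varphi_0$-ample. The vanishing theorem \cite[Theorem 1.7]{Fuj14} gives $R^1\varphi_{0*}\cO_{X_0}=0$.

Viewing $\varphi_0$ as a map of topological spaces, we obtain exact sequences
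\[
0\longrightarrow\cO_{Z_0}\xrightarrow{\ t^{n+1}\ }\varphi_{0*}\cO_{X_{n+1}}\longrightarrow\varphi_{0*}\cO_{X_n}\longrightarrow0.
\]
Hence the ringed spaces $Z_n=(Z_0,\varphi_{0*}\cO_{X_n})$ are schemes, flat over $R/t^{n+1}$ and compatible with reduction. Their limit is a formal $R$-scheme $\fZ$ with a morphism $\varphi\colon\fX\to\fZ$ over $\Spf A$ satisfying $\varphi_*\cO_\fX=\cO_\fZ$. Properness is checked on special fibers. The morphism $\varphi$ is projective because $-L$ is the restriction of $-(K_\fX+B)$. Finally, if $V$ is the algebraization over $\Spf C\subseteq\fZ$, then $V$ is normal and $C=H^0(V,\cO_V)$. Thus $C$ is normal.
\end{proof}

Either $\dim\fZ<\dim\fX$, or the algebraizations of $\varphi$ are birational. In the second case we call $\varphi$ \textsl{birational}, and we let $N\subseteq\fZ$ be the closed locus over which $\varphi$ is not an isomorphism. By $(ii)$, the locus $N$ meets $Z_0$. We say that a subvariety or a divisor \textsl{lies over} $N$ if its image is contained in $N$.

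\subsection{Flips}
\begin{proposition}[Flips exist]\label{prop:flip}
Suppose $\varphi$ is birational. There are a tame pair $(\fX^+,\Delta^+)$ and a projective morphism $\varphi^+\colon\fX^+\to\fZ$ with the following properties.
\begin{enumerate}[label=$(\roman*)$]
\item $\varphi^+$ is an isomorphism outside $N$, and no prime divisor on $\fX^+$ lies over $N$. The divisor $\Delta^+$ is the transform of $\Delta$, and $K_{\fX^+}+B^+$ is $\varphi^+$-ample.
\item Let $p$ and $q$ be the projections from the normalized graph of $\fX\dashrightarrow\fX^+$. Then
\[
F=p^*(K_\fX+B)-q^*(K_{\fX^+}+B^+)
\]
is effective, and its support is the whole preimage of $N$.
\item There is an injective assignment $W^+\mapsto W$ from strata of $\fX^+$ to strata of $\fX$, compatible with the defining chains. Corresponding strata are birational over $Z_0$, and are isomorphic as pairs outside $N$. On a common resolution, the pullback of $K_W+B_W$ minus that of $K_{W^+}+B_{W^+}$ is an effective divisor $F_W$ whose support is the whole preimage of $N$.
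\end{enumerate}
\end{proposition}
\begin{proof}
For $(i)$ and $(ii)$, we work with the algebraization $V\to\Spec C$ over a connected chart of $\fZ$.

\step{1}{Construction of $\fX^+$.}
Since $-(K_V+B)$ is ample, Lemma \ref{lem:perturb} gives a klt pair with $K_V+B_\varepsilon\sim_\QQ(1-\varepsilon)(K_V+B)$ for some $0<\varepsilon<1$. Lyu and Murayama \cite[Theorem B]{LM} prove that the relative log canonical ring of a klt pair is finitely generated, provided that the pair is projective over an excellent $\QQ$-scheme with a dualizing complex and its log canonical divisor is relatively big. Bigness is automatic here, since $V\to\Spec C$ is birational. Hence, for $m$ sufficiently divisible,
\[
\bigoplus_{j\ge0}H^0\bigl(V,\cO_V(jm(K_V+B))\bigr)
\]
is generated in degree one. Its $\Proj$ is a normal scheme $V^+$. The construction commutes with flat base change, so the completions of the schemes $V^+$ glue to $\varphi^+\colon\fX^+\to\fZ$. This is an isomorphism outside $N$.

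On the normalized graph $\tilde V$, write $mp^*(K_V+B)=M'+F'$, where $F'\ge0$ is the fixed part and $\cO(M')=q^*\cO(1)$. For $E\ge0$ a $p$-exceptional divisor and $j\ge1$, we have
\[
H^0(\tilde V,jM'+F'+E)\subseteq H^0\bigl(\tilde V,jmp^*(K_V+B)+E\bigr)=H^0(\tilde V,jM').
\]
Thus $q_*\cO(F'+E)=\cO_{V^+}$, so $F'$ and all $p$-exceptional divisors are $q$-exceptional. Let $\Delta^+$ be the transform of $\Delta$, so that $B^+=\Delta^++\dv(t)$ is the transform of $B$. Pushing forward by $q$ shows that $m(K_{V^+}+B^+)$ is Cartier and ample, and that $mF=F'$.

\step{2}{The support of $F$.}
Clearly $F$ vanishes away from the preimage of $N$. The divisor $-F$ is the sum of the pullbacks of the relatively ample divisors $-(K_V+B)$ and $K_{V^+}+B^+$. Let $z\in N$. The fiber $V_z$ has positive dimension, so $\tilde V_z$ contains a curve on which $F$ is negative. Hence $\tilde V_z$ meets $\Supp F$. If the connected fiber $\tilde V_z$ were not contained in $\Supp F$, it would contain a curve on which $F$ is positive, which is impossible. This proves $(ii)$. Since $F$ is $q$-exceptional, $(i)$ follows.

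By $(ii)$, log discrepancies do not decrease, and they strictly increase for divisors lying over $N$. Thus $(\fX^+,B^+)$ is lc, and none of its lc centers lies over $N$. Condition (T1) therefore passes to $\fX^+$.

\step{3}{The strata.}
No component of $X_0^+$ lies over $N$, so each is the transform of a component of $X_0$. Let $W^+$ and $W$ be their normalizations. A common resolution of $W$ and $W^+$ maps to the normalized graph. The residue isomorphisms defining the two differents agree outside $N$, so $F_W$ is the pullback of the $\QQ$-Cartier divisor $F$. It is therefore effective with the stated support.

As in Step 2, it follows that no lc center of $(W^+,B_{W^+})$ lies over $N$. This has two consequences. First, (T2) for $W$ implies (T2) for $W^+$. Second, each component of $\lfloor B_{W^+}\rfloor$ is the transform of a component of $\lfloor B_W\rfloor$. We can thus repeat the argument with $F_W$ in place of $F$. Induction on the length of the chain proves $(iii)$ and (T2).
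\end{proof}

\begin{definition}\label{def:step}
We call the map $(\fX,\Delta)\dashrightarrow(\fX^+,\Delta^+)$ a \textsl{step of the minimal model program}. A step may contract divisors.
\end{definition}

Set $H^+=\lambda^{-1}(\varphi_0^{+*}M-L^+)\in\Pic(X_0^+)\otimes\QQ$. For rational $c$, we have
\begin{equation}\label{eq:scale}
L+cH=\frac c\lambda\,\varphi_0^*M+\Bigl(1-\frac c\lambda\Bigr)L,\qquad
L^++cH^+=\frac c\lambda\,\varphi_0^{+*}M+\Bigl(1-\frac c\lambda\Bigr)L^+.
\end{equation}
Thus $L^++cH^+$ is ample for $c$ slightly less than $\lambda$. In particular, $X_0^+$ is projective, and $(\fX^+,\Delta^+,H^+)$ again satisfies the conventions of \S\ref{ss:mmpconv}.

\subsection{Termination}
Iterating the construction produces triples $(\fX^i,\Delta^i,H_i)$ for $i\ge0$, loci $N_i\subseteq\fZ^i$, and rational numbers $c_0=\lambda_{-1}>\lambda_0>\lambda_1>\cdots>0$. By convexity,
\begin{equation}\label{eq:ample}
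L_i+cH_i\text{ is ample for }\lambda_i<c<\lambda_{i-1}.
\end{equation}
The process stops when $L_i$ is nef or the contraction is not birational. To show that it stops, we need one fact about varieties.

\begin{lemma}[Finiteness of ample models on a ray]\label{lem:finite}
Let $(W,B_W)$ be an lc pair that is projective over an affine $k$-scheme of finite type, and let $M$ be an ample $\QQ$-divisor. There is a finite set $\Xi\subseteq(0,\infty)$ such that, on each component of $(0,\infty)-\Xi$, all big divisors $K_W+B_W+\tau M$ with $\tau$ rational have the same ample model.
\end{lemma}
\begin{proof}
After rescaling $M$ and choosing it general in its $\QQ$-linear system, we may assume that $K_W+B_W+M$ is ample and that $(W,B_W+M)$ is lc. By Theorem \ref{thm:GM}, either $(W,B_W)$ has a minimal model or $K_W+B_W$ is not pseudoeffective. Under these hypotheses, \cite[Theorem 1.7]{HH20} gives a terminating $(K_W+B_W)$-minimal model program with scaling of $M$, without assuming $\QQ$-factoriality. Let $\Xi$ consist of $1$ and its positive scaling numbers.

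Consider a component $I$ of $(0,\infty)-\Xi$. The claim is clear for $I=(1,\infty)$, and it is vacuous if $I$ lies below the pseudoeffective threshold. Otherwise, a single variety in the program is a weak lc model of $(W,B_W+\tau M)$ for all $\tau\in I$. On that variety, the transforms of our divisors are nef, and hence semiample by Theorem \ref{thm:GM}. Their degree on a given curve is a nonnegative affine function of $\tau$ on the open interval $I$, so it vanishes identically or nowhere. Thus they all define the same contraction.
\end{proof}

\begin{proposition}[Termination]\label{prop:term}
The process above stops after finitely many steps.
\end{proposition}
\begin{proof}
Suppose it does not. We will discard finitely many initial steps several times, and renumber each time. Thus we may assume that the injections of Proposition \ref{prop:flip}$(iii)$ are all bijective. Each stratum of $\fX^0$ then gives a sequence of strata
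\[
(W_0,B_0)\dashrightarrow(W_1,B_1)\dashrightarrow\cdots.
\]
Write $F_i$ for the divisor $F_W$ attached to the map $W_i\dashrightarrow W_{i+1}$. We claim that $F_i=0$ for $i\gg0$. Equivalently, the common image of $W_i$ and $W_{i+1}$ in $Z^i_0$ misses $N_i$. Applied to the components of $X^0_0$, the claim says that $N_i$ misses $Z_0^i$ for $i\gg0$, which is a contradiction.

We prove the claim by induction on $\dim W_0$, the case of a point being trivial. By the inductive hypothesis, we may assume for all $i$ that the images of $\lfloor B_i\rfloor$ and $\lfloor B_{i+1}\rfloor$ miss $N_i$. Each map $W_i\dashrightarrow W_{i+1}$ then identifies a neighborhood of $\lfloor B_i\rfloor$ with a neighborhood of $\lfloor B_{i+1}\rfloor$.

\step{1}{For $i\gg0$, no prime divisor on $W_{i+1}$ lies over $N_i$.}
Let $\mathcal E$ be the set of prime divisors $E$ over $W_0$ such that $a(E;W_0,B_0)<1$ and the center of $E$ is not contained in $\lfloor B_0\rfloor$. This set is finite by (T2) and \cite[Proposition 2.36]{KM98}. Suppose a prime divisor $E$ on $W_{i+1}$ lies over $N_i$. By Proposition \ref{prop:flip}$(iii)$ and \eqref{eq:dcc},
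\[
a(E;W_0,B_0)\le a(E;W_i,B_i)<a(E;W_{i+1},B_{i+1})\in1-\Lambda.
\]
The divisor $E$ is disjoint from $\lfloor B_{i+1}\rfloor$, so its center on $W_0$ is not contained in $\lfloor B_0\rfloor$. Hence $E\in\mathcal E$. If this happened for infinitely many $i$, then some $E\in\mathcal E$ would occur infinitely often. Its log discrepancies would give a strictly increasing sequence in $1-\Lambda$, contradicting the DCC for $\Lambda$.

We may now assume that no map $W_i\dashrightarrow W_{i+1}$ extracts a divisor, and that $F_i$ is exceptional over $W_j$ whenever $i<j$.

\step{2}{For $j\gg0$, the map $W_j\dashrightarrow W_{j+1}$ is an isomorphism.}
Choose rational numbers $c_j\in(\lambda_j,\lambda_{j-1})$ for $j\ge0$, and write $H_i$ also for its pullback to $W_i$. Take a common resolution of $W_0,\dots,W_j$, with projections $p_i$. By \eqref{eq:scale},
\[
p_0^*(K_{W_0}+B_0+c_jH_0)\sim_\QQ p_j^*(K_{W_j}+B_j+c_jH_j)+\sum_{i<j}\Bigl(1-\frac{c_j}{\lambda_i}\Bigr)F_i.
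\]
The sum is effective and $p_j$-exceptional. By \eqref{eq:ample}, it follows that $K_{W_0}+B_0+c_jH_0$ is big with ample model $W_j$.

The divisor $M=K_{W_0}+B_0+c_0H_0$ is ample. For $j\ge1$, the divisor $K_{W_0}+B_0+c_jH_0$ is a positive multiple of $K_{W_0}+B_0+\tau_jM$, where $\tau_j=c_j/(c_0-c_j)$. The $\tau_j$ strictly decrease, so they eventually lie in a single interval of Lemma \ref{lem:finite}. This proves Step 2.

For such $j$, the divisor $F_j$ is the pullback of a divisor on $W_{j+1}$. It is also exceptional over $W_{j+1}$. Hence $F_j=0$, as claimed.
\end{proof}

\subsection{Abundance}\label{ss:proofC}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Choose $H$ with $L+H$ ample and run the process above. By Proposition \ref{prop:term}, it stops at some $(\fX^l,\Delta^l)$. If it stops at a contraction that is not birational, then $(ii)$ holds.

Otherwise $L_l$ is nef. Its pullback to the normalization of $X^l_0$ is semiample by Theorem \ref{thm:GM}. Hacon and Xu \cite[Theorem 1.4]{HX16} prove that the log canonical divisor of an slc pair, projective over a base, is relatively semiample whenever its pullback to the normalization is. By Lemma \ref{lem:slc}, the class $L_l$ is therefore semiample. Theorem \ref{thm:E} now gives $(i)$.
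\end{proof}

\section{Good minimal models for rigid analytic spaces}
In this section, we prove Theorem \ref{thm:A} and Corollary \ref{cor:B}. To allow valuations that are not discrete, we realize $X$ as a generic member of a family over $k((t))$.

\subsection{Conventions}\label{ss:generic}
Let $k$ be the residue field of $K$. By Hensel's lemma, we may fix a field of representatives $k\subseteq\cO_K$.

We use the following facts about a proper morphism $f$ from a rigid space to a reduced rigid space $Y$ in characteristic zero \cite[Chapters 6 and 10]{Duc18}. The Berkovich points of $Y$ over which $f$ is smooth form a Zariski open set. There is a dense Zariski open subset of $Y$ over which $f$ is flat. If the source is smooth (resp.\ normal), then over a smaller such subset $f$ is smooth (resp.\ has geometrically normal fibers).

\subsection{Spreading out}
The following argument is that of Conrad and Gabber; cf.\ \cite[Proposition 13.15]{BMS18}. We include it in order to keep track of the special fiber and of the boundary.

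\begin{lemma}\label{lem:spread}
Let $\fX$ be a flat proper formal $\cO_K$-scheme with projective special fiber $\fX_k$, and let $\fD_1,\dots,\fD_r$ be flat closed formal subschemes. There are an element $t\in K$ with $0<|t|<1$ and a $k[[t]]$-subalgebra $A\subseteq\cO_K$, topologically of finite type, with the following property. The datum $(\fX,\fD_j)$ is the base change of a flat proper datum $(\cX,\cD_j)$ over $\Spf A$ whose reduction modulo $t$ is projective over $A/tA$.
\end{lemma}
\begin{proof}
If $K$ is discretely valued, take $A=\cO_K\simeq k[[t]]$. In general, the proper $k$-scheme $\fX_k$, together with its closed subschemes $\fD_{j,k}$, has a versal formal deformation over a quotient $R_0$ of some $k[[x_1,\dots,x_d]]$ \cite{Sch68}.

Fix $\varpi\in K$ with $0<|\varpi|<1$. Set $O_0=k$, and set $O_n=\cO_K/\varpi^n$ for $n\ge1$. Each $O_n$ is the filtered union of its finite local $k$-subalgebras. Suppose we are given $\rho_n\colon R_0\to O_n$ and an isomorphism between the induced deformation and $(\fX,\fD_j)\otimes O_n$. By \cite[\S8 and 11.2.6]{EGAIV}, the datum $(\fX,\fD_j)\otimes O_{n+1}$ descends to a flat datum over a finite subalgebra $O'\subseteq O_{n+1}$. After enlarging $O'$, we may assume that its image $O''\subseteq O_n$ contains $\rho_n(R_0)$ and that the given isomorphism descends to $O''$. Versality for $O'\to O''$ lifts both $\rho_n$ and the isomorphism. In the limit, we obtain a continuous map $\rho\colon R_0\to\cO_K$ inducing $(\fX,\fD_j)$.

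Choose $t\ne0$ with $\max_i|\rho(x_i)|\le|t|<1$. Let $A$ be the image of the map $k[[t]]\langle y_1,\dots,y_d\rangle\to\cO_K$ given by $y_i\mapsto\rho(x_i)/t$. Then $\rho$ factors through $A$ and sends the maximal ideal of $R_0$ into $tA$. Let $(\cX,\cD_j)$ be the pullback of the versal deformation to $\Spf A$. The reduction of $\cX$ modulo $t$ is $\fX_k\times_k\Spec(A/tA)$, which is projective.
\end{proof}

\subsection{Existence of good minimal models and Fano fibrations}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\Delta=\sum b_jD_j$. Choose a formal model of $X$ with projective special fiber, and apply Lemma \ref{lem:spread} to this model and the closures of the $D_j$.

\step{1}{Running the program in a family.}
The inclusion $A\subseteq\cO_K$ defines a $K$-valued point $y$ of the integral affinoid $Y=\Sp A[1/t]$. The fiber of $\cX$ at $y$ is $X$. Since $A\to K$ is injective, $y$ lies in every dense Zariski open subset of $Y$.

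By flatness, the family and its divisors are relatively snc along the fiber at $y$. They are therefore relatively snc over a smooth dense Zariski open subset of $Y$. Let $U$ be its preimage. Replace $\cX$ by the reduced closure of $U$ and apply Lemma \ref{lem:tame}. Adjoin $t^{1/e}$ to $K$, and replace $A$ by $A\otimes_{k[[t]]}k[[t^{1/e}]]$. The new $Y$ is finite \'etale over the old one. Hence $y$ lifts to a point that still lies in every dense Zariski open subset.

Keeping only the connected component that meets the fiber at $y$, we obtain a tame pair $(\fX^0,\Delta^0)$. It satisfies the hypotheses of Theorem \ref{thm:C}, and its fiber at $y$ is $(X,\Delta)$. Let $(\fX^l,\Delta^l)$ be the output of that theorem, together with $\fX^l\to\fZ$ in case $(ii)$.

Resolve the main component of the fiber product of the graphs of the steps. We obtain a regular $\fW$ with projective birational morphisms $p\colon\fW\to\fX^0$ and $q\colon\fW\to\fX^l$. We may assume that their exceptional loci are divisors, and that these form an snc divisor together with the transform of $\Delta^0$. By Proposition \ref{prop:flip}, no step extracts a divisor, and any divisor contracted by a step lies in the support of the corresponding $F$. Hence conditions $(a)$ and $(b)$ of Definition \ref{def:negative} hold for $p$ and $q$.

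\step{2}{Passing to the fiber at $y$.}
We pass to rigid generic fibers and apply \S\ref{ss:generic}. Over a smooth dense Zariski open subset of $Y$, the following hold:
\begin{itemize}
\item $\fW$ and all intersections of components of its snc divisor are smooth over the base.
\item $\fX^l$, and $\fZ$ if present, are flat with geometrically normal fibers.
\item The images of the components of the snc divisor in $\fX^0$ and in $\fX^l$ are flat.
\end{itemize}
This subset contains $y$. By flatness, each of these subspaces has the same codimension in the fiber at $y$ as in the total space. Thus $p_y$ and $q_y$ are bimeromorphic, and their exceptional divisors are the fibers of those of $p$ and $q$. The canonical divisors restrict to those of the fibers, since the fibers are normal and the families are smooth along the smooth loci of the fibers. Hence $(a)$ and $(b)$ hold at $y$. By $(b)$, the fiber $(X',\Delta')$ of $(\fX^l,\Delta^l)$ is lc, so it is a negative model of $(X,\Delta)$.

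Semiampleness and relative ampleness pass to the fiber. In case $(ii)$, so do surjectivity, connectedness of the geometric fibers, and the inequality of dimensions. Finally, the base change of $\fX^l$ along $A\to\cO_K$, modulo torsion, is a formal model of $X'$ with projective special fiber.
\end{proof}

\subsection{Abundance, finite generation, and uniruledness}
\begin{proof}[Proof of Corollary \ref{cor:B}]
The assertions are insensitive to finite extensions of $K$, so we may assume that $X$ is geometrically connected.

Blowing up preserves projective reduction. Indeed, let $\cI$ be a finitely presented formal model of the ideal being blown up. The blowup is closed in the generic fiber of $\bP(\cI)$, and its closure there has projective special fiber. By \cite{Tem18}, there is thus a log resolution $\pi\colon\tilde X\to X$ with projective reduction. Let $\tilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then
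\[
K_{\tilde X}+\tilde\Delta=\pi^*(K_X+\Delta)+E
\]
with $E$ effective and exceptional. Apply Theorem \ref{thm:A} to $(\tilde X,\tilde\Delta)$. We use the notation of Definition \ref{def:negative} and set $r=\pi\circ p$.

For $(i)$, consider
\[
G=p^*E-F=q^*(K_{X'}+\Delta')-r^*(K_X+\Delta).
\]
The divisor $-G$ is $q$-nef and $q_*G\ge0$. The negativity lemma, applied to the algebraizations of $q$ over affinoids, gives $G\ge0$. In case $(ii)$ of Theorem \ref{thm:A}, a general fiber of $W\to Z$ is projective. It contains a curve $C\not\subseteq\Supp G$ that is not contracted by $q$. The formula for $G$ gives $G\cdot C<0$, which is impossible. Hence $K_{X'}+\Delta'$ is semiample. Now $G$ is $r$-nef and $r_*G\le0$, so $G\le0$ by the negativity lemma. Thus $G=0$, and $r^*(K_X+\Delta)$ is semiample. Since $r_*\cO_W=\cO_X$, so is $K_X+\Delta$.

For $(ii)$, the log canonical rings of $(X,\Delta)$ and $(X',\Delta')$ agree in sufficiently divisible degrees. For a Fano fibration, they vanish in positive degrees. If $K_{X'}+\Delta'$ is semiample, then by Stein factorization and GAGA a Veronese subring is the section ring of an ample sheaf on a projective variety. It is therefore finitely generated. The full ring is a domain. Multiplication by a suitable nonzero homogeneous element thus embeds the sum of the pieces in any one residue class of degrees into the Veronese subring. Hence the full ring is a finite module over that subring.

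For $(iii)$, take $\Delta=0$ and $\tilde X=X$. If all plurigenera vanish, then Theorem \ref{thm:A} gives a Fano fibration. A general fiber $W_z$ of $W\to Z$ is smooth, projective, and birational to an lc Fano variety. It is uniruled by \cite{MM86}. Over a finite extension, it thus contains a rational curve through a general point on which its tangent bundle is globally generated. The normal bundle of $W_z$ in $W$ is trivial, and $T_W\to p^*T_X$ is generically surjective along the curve. The image of the curve in $X$ is therefore as required.

Conversely, suppose $g\colon\bP^1\to X$ is nonconstant and $g^*T_X$ is globally generated. Then $\deg g^*\omega_X<0$, so every pluricanonical form pulls back to zero, as a section of a line bundle, under every infinitesimal deformation of $g$. Since $H^1(\bP^1,g^*T_X(-1))=0$, every infinitesimal deformation of the point $g(0)$ is induced by a deformation of $g$. The form therefore vanishes in the completed local ring of $X$ at $g(0)$, and so it is zero.
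\end{proof}

\end{document}
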